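\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb Z_{\geq 0}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\La}{\Lambda^{\mathrm{aff}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hilb}{Hilb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmm}{Theorem}
\numberwithin{equation}{section}

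\begin{document}
\title{Howe duality and affine supersymmetric polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We combine Howe duality with a calculus of green and red clasps to find the defining relations of the algebra of affine supersymmetric polynomials in $m+n$ variables. We deduce, for all $m$ and $n$, the conjecture of Molev and Mukhin that its Hilbert series counts plane partitions over the $(m,n)$-hook. We also prove the super analogue of the Beilinson--Drinfeld--Ra\"is--Tauvel theorem for $\gl_{m|n}$ (and for $\osp_{2m+1|2n}$): all invariant polynomials on the arc space are generated by Taylor coefficients of supertraces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given variables $v=(v_1,\dots,v_N)$, let $\C\{v\}$ be the polynomial ring on the coefficients of the series $v_i(z)=\sum_{r\geq0}v_i[r]z^r$. For a polynomial or rational function $\varphi$ we write $\varphi[r]$ for the coefficient of $z^r$ in $\varphi(z)=\varphi(v(z))$. The algebra of \textit{affine supersymmetric polynomials} is the subalgebra
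\[
\La(m|n)\subset\C\{x_1,\dots,x_m,y_1,\dots,y_n\}
\]
generated by all $p_k[r]$, where $p_k=\sum_i x_i^k-\sum_j y_j^k$ and $k\geq1$. The variables $x_i[r]$ and $y_j[r]$ have \textit{degree} $1$, \textit{order} $r$ and \textit{weight} $r+1$.

Molev and Mukhin \cite{MM} introduced this algebra. They conjectured that its Hilbert series counts plane partitions with a forbidden position \cite[Conjecture 3.2]{MM}. They also proposed a super analogue of the Beilinson--Drinfeld--Ra\"is--Tauvel theorem \cite[Section 1.2]{MM}, which would identify $\La(m|n)$ with the invariants of the arc space of $\gl_{m|n}$. They proved both statements for $m=n=1$. We prove both for all $m,n$, by first finding a presentation of $\La(m|n)$.

Exchanging $x$ and $y$ lets us assume $m\geq n$. Put $P(\zeta)=\prod_i(\zeta-x_i)$ and $Q(\zeta)=\prod_j(\zeta-y_j)$, and expand
\begin{equation}\label{eq-PQ}
\frac{P(\zeta)}{Q(\zeta)}=S(\zeta)+\sum_{k\geq0}c_k\zeta^{-k-1},\qquad
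S(\zeta)=\zeta^{m-n}+s_1\zeta^{m-n-1}+\dots+s_{m-n}.
\end{equation}
For a Young diagram $\lambda$, let $\ell(\lambda)$ be its number of rows and set
\[
Z_\lambda(q,t)=\prod_{\square\in\lambda}\frac{q^{2l}}{(1-q^{l+1}t^{a})(1-q^{l}t^{a+1})},
\]
where $a$ and $l$ are the arm and leg lengths of $\square$.

\begin{thmm}(\textbf{The presentation})
For $m\geq n$, the algebra $\La(m|n)$ is generated by the $s_i[r]$ and $c_k[r]$, and its ideal of relations is generated by the green clasps of height $n+1$ from Definition \ref{defn-green}. If $q$ records degree and $t$ records order, its Hilbert series is
\begin{equation}\label{eq-main}
\prod_{i=1}^{m-n}\prod_{r\geq0}\frac1{1-q^it^r}\;\cdot\sum_{\ell(\lambda)\leq n}q^{(m-n+1)|\lambda|}Z_\lambda(q,t).
\end{equation}
\end{thmm}

Setting $t=q$ gives the first statement.

\begin{thmm}(\textbf{The Molev--Mukhin conjecture})
The dimension of the weight $K$ part of $\La(m|n)$ is the number of plane partitions $\pi$ of $K$ with $\pi_{m+1,n+1}=0$.
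\end{thmm}

The proof of the presentation also describes leading terms. From these we obtain a characterization of $\La(m|n)$ by a cancellation property (Theorem \ref{thm-cancel}), and then the second statement.

\begin{thmm}(\textbf{The invariants of arc spaces})
Let $\g=\gl_{m|n}$ or $\g=\osp_{2m+1|2n}$. The algebra of $\g[z]$-invariant polynomial functions of $X(z)\in\g[[z]]$ is generated by the coefficients of the series $\str X(z)^k$. It is isomorphic to $\La(m|n)$.
\end{thmm}

\subsection{The framework}

The model for the last theorem is the following result of Ra\"is--Tauvel \cite{RT} and Beilinson--Drinfeld, see \cite[Theorem 3.4.2]{Fr}. For a reductive Lie algebra $\g$, the $\g[z]$-invariant polynomials on $\g[[z]]$ are generated by the $\varphi[r]$ with $\varphi\in\C[\g]^{\g}$. Its proof relies on $\C[\g]^\g$ being a polynomial ring. For $\gl_{m|n}$ the invariants are the supersymmetric polynomials \cite{Se,St}, which are not even finitely generated when $mn>0$.

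After \cite{MM}, affine supersymmetric polynomials were studied by Adamovi\'c and Nakatsuka \cite{AN} for $\gl_{2|1}$, and by Adamovi\'c, Feigin and Nakatsuka \cite{AFN} for $\gl_{m|1}$. They determined the center $\mathfrak z(\widehat\g)$ at the critical level in these cases, and found its character to be the generating function of plane partitions. To our knowledge, both statements of Molev and Mukhin were open for all $m,n\geq2$. Knowing the center does not by itself settle either of them, since taking symbols gives only inclusions
\begin{equation}\label{eq-sandwich}
\La(m|n)\;\subset\;\operatorname{gr}\mathfrak z(\widehat\g)\;\subset\;\{\text{invariants of }\g[[z]]\}.
\end{equation}
What is needed is a lower bound on the left and an upper bound on the right.

Our calculus resembles the green--red webs of Tubbenhauer, Vaz and Wedrich \cite{TVW}. They keep exterior powers (green) and symmetric powers (red) in one calculus, tied together by a single relation on two strands. A Young diagram is represented by green clasps on its columns composed with red clasps on its rows. Howe duality shows that no relation is missing, and in rank $n$ the only additional relation kills green edges with label greater than $n$.

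We work in a commutative algebra. The span of the $c_k[r]$, graded by $k+r$, has the same Hilbert series as $E\otimes E$, where $E$ has one basis vector in each degree $\geq0$. Howe duality \cite{Ho} states
\begin{equation}\label{eq-howe}
\mathrm{Sym}(E\otimes E)\cong{\textstyle\bigoplus_\lambda}\, S_\lambda E\otimes S_\lambda E .
\end{equation}
Our green and red clasps take the places of $\bigwedge^kE\otimes\bigwedge^kE$ and $\mathrm{Sym}^iE\otimes\mathrm{Sym}^iE$. There are two things to prove.
\begin{enumerate}[label=(\Roman*)]
\item A green and a red clasp that share two strands compose to zero. This makes the passage from columns to rows triangular in $\lambda$.
\item The diagonal block for $\lambda$ has graded rank at least $Z_\lambda$. Our spaces are not given as modules for $\mathrm{GL}(E)\times\mathrm{GL}(E)$, so we cannot appeal to irreducibility. Instead we compare this block with the cohomology of hyperquot schemes on $\PP^1$.
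\end{enumerate}
The dimension count in \eqref{eq-howe} then turns all the bounds into equalities.

\begin{rem}
We use the terminology of \cite{TVW}, but none of its theorems. Several ideas are borrowed. Filtering determinantal rings by shapes goes back to \cite{DEP}, see \cite{Co} for Hankel matrices and \cite{LS} for arcs of generic matrices. For $n=1$ our relations describe reduced arc spaces of Veronese cones, as studied by Dumanski and Feigin \cite{DF}. The geometry in (II) was suggested by the appearance of $Z_\lambda$ in Mellit's count of vector bundles with a nilpotent endomorphism \cite{Me}, which builds on \cite{Sc}.
\end{rem}

\subsection{Outline of the paper}

Section \ref{sec-clasps} sets up the clasps and proves (I). Section \ref{sec-proof} proves (II) and the presentation. In Section \ref{sec-app} we count plane partitions, establish the cancellation property and determine the invariants for $\gl_{m|n}$. Section \ref{sec-osp} carries the last result over to $\osp_{2m+1|2n}$.

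\section{The clasp calculus}\label{sec-clasps}

Here we replace $\La(m|n)$ by an algebra $A_n$ that does not depend on $m$, and we construct elements of $A_n$ with known leading terms.

\subsection{Definition of the algebra $A_\infty$ and its quotients}

\begin{defn}
Let $A_\infty$ be the polynomial ring on symbols $c_k[r]$ with $k,r\geq0$. We give $c_k[r]$ the tridegree $(1,k,r)$, call the three entries \textit{size}, \textit{degree} and \textit{order}, and record them by $w,q,t$. Define
\[
\Phi_n\colon A_\infty\to\C\{a_1,\dots,a_n,y_1,\dots,y_n\},\qquad
c_k[r]\mapsto\Big(\sum_{b=1}^n a_by_b^k\Big)[r],
\]
and let $A_n$ be its image. The map is homogeneous if $a_b[r]$ and $y_b[r]$ have tridegrees $(1,0,r)$ and $(0,1,r)$.
\end{defn}

Note that $A_n$ consists of $S_n$-invariant elements of $A_1^{\otimes n}$. We write $A_1^{(i)}$ for the part of $A_1$ of size $i$.

\begin{rem}\label{rem-jac}
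Let $\C[v]\subset\C[v']$ be polynomial rings in the same number of variables. Then the Jacobian is non-zero. For $r\geq1$ we have $v_i[r]=\sum_j(\partial v_i/\partial v_j')[0]\,v_j'[r]$ plus a polynomial in the $v'_j[r']$ with $r'<r$. Hence $\C\{v\}\to\C\{v'\}$ is injective.
\end{rem}

We write $\C[P,y]$, $\C\{P,Q\}$ and so on when the non-leading coefficients of $P$ or $Q$ are used as variables.

\begin{lem}\label{lem-reduce}
For $m\geq n$, the substitution
\begin{equation}\label{eq-subst}
P=SQ+\sum_{b=1}^na_b\,\frac{Q}{\zeta-y_b}
\end{equation}
embeds $\C\{P,y\}$ in $\C\{s,a,y\}$ and identifies $\La(m|n)$ with $\C\{s\}\otimes A_n$.
\end{lem}

\begin{proof}
The substitution is invertible where the $y_b$ are distinct. By Remark \ref{rem-jac}, $\C\{P,y\}$ is therefore a subring of both $\C\{x,y\}$ and $\C\{s,a,y\}$. Since $P/Q=\zeta^{m-n}\exp(-\sum_kp_k\zeta^{-k}/k)$, the algebra $\La(m|n)$ is generated by the $s_i[r]$ and $c_k[r]$ from \eqref{eq-PQ}. Finally, \eqref{eq-subst} gives $c_k=\sum_ba_by_b^k$.
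\end{proof}

\subsection{The rank one case}

The next lemma uses a functional model of the dual space in the manner of \cite{FS}.

\begin{lem}\label{lem-one}
\begin{enumerate}[label=(\alph*)]
\item The Hilbert series of $A_1^{(i)}$ is $\prod_{e=0}^{i-1}(1-qt^e)^{-1}(1-t^{e+1})^{-1}$.
\item Let $f\in\C\{a,y\}$. Suppose that there are $h_0,h_1,\ldots\in\C\{a,y\}$, almost all zero, with $\partial f/\partial y[k]=\sum_{j\geq0}a[j]h_{k+j}$ for all $k\geq0$. Then $f\in A_1$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(a)}: The graded dual of the size $i$ part of $\C\{a,y\}$ is
\[
B=\C[z_1,\dots,z_i]^{S_i}[\sigma_0,\sigma_1,\dots].
\]
Here $G\sigma^\gamma$ acts by applying $\prod_k(\partial/\partial y[k])^{\gamma_k}$, setting all $y[k]$ to zero, and sending $a[r_1]\cdots a[r_i]$ to the coefficient of $z_1^{r_1}\cdots z_i^{r_i}$ in $G$. The space $A_1^{(i)}$ is spanned by the coefficients of $\Psi=\prod_{j=1}^ia(z_j)\exp(\epsilon_jy(z_j))$, viewed as a series in $z$ and $\epsilon$. We have
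\[
(G\sigma^\gamma,\Psi)=G(z)\prod_k\Big(\sum_j\epsilon_jz_j^k\Big)^{\gamma_k}.
\]
So the annihilator of $A_1^{(i)}$ is the kernel of the ring map $B\to\C[z,\epsilon]$ with $\sigma_k\mapsto\sum_j\epsilon_jz_j^k$. This kernel contains
\[
\omega_k=\sum_{j=0}^i(-1)^je_j(z)\,\sigma_{k+i-j}\qquad(k\geq0),
\]
where the $e_j$ are the elementary symmetric polynomials. The quotient of $B$ by the $\omega_k$ is $\C[e_1,\dots,e_i,\sigma_0,\dots,\sigma_{i-1}]$, and it embeds in $\C[z,\epsilon]$ because the Vandermonde determinant is non-zero. Thus the $\omega_k$ generate the annihilator, and this polynomial ring is the graded dual of $A_1^{(i)}$.

\textbf{(b)}: We may assume that $f$ has size $i$ and the $h_k$ have size $i-1$. If $i=0$, then $f$ is constant. Otherwise fix $\gamma$, and define a linear form $\chi$ on $\C[z_1]\otimes\C[z_2,\dots,z_i]^{S_{i-1}}$ by $\chi(z_1^jH)=(H\sigma^\gamma,h_j)$. The hypothesis gives $(G\sigma^\gamma\sigma_k,f)=\chi(z_1^kG)$ for every symmetric $G$. Hence
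\[
(G\sigma^\gamma\omega_k,f)=\chi\Big(z_1^kG\prod_{j=1}^i(z_1-z_j)\Big)=0.
\]
All trigraded pieces are finite-dimensional, so $f\in A_1^{(i)}$.
\end{proof}

\subsection{Red clasps and the two-strand relation}

Let $\lambda$ be a Young diagram with boxes $(b,j)$, where $b$ is the row and $j$ the column. Put $A^\lambda=\bigotimes_bA_1^{(\lambda_b)}$. For $n\geq\ell(\lambda)$ and $f\in A_1^{\otimes n}$, let $f_\lambda\in A^\lambda$ be the component of $f$ of size $\lambda_b$ in the $b^{\text{th}}$ factor. We think of $f\mapsto\Phi_n(f)_\lambda$ as placing a \textit{red clasp} on each row of $\lambda$.

A \textit{filling} $r$ of $\lambda$ assigns an integer $r_{b,j}\geq0$ to each box. It is \textit{sorted} if it weakly increases along rows. Its \textit{depth} is $\dep(r)=\sum_{b,j}j\,r_{b,j}$. The depth depends only on the vector $d=(d_1,d_2,\dots)$ of column sums, so we also write $\dep(d)$. For a polynomial $g$ in variables $u_{b,j}$ indexed by the boxes, define $\langle g;r\rangle_\lambda\in A^\lambda$ by linearity from
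\[
\Big\langle\prod u_{b,j}^{k_{b,j}};r\Big\rangle_\lambda=\prod(a_by_b^{k_{b,j}})[r_{b,j}].
\]
These elements span $A^\lambda$. For a single row we omit the index $b$.

\begin{lem}(\textbf{The two-strand relation})\label{lem-two}
If $p$ is a polynomial of degree at most $e$ in one variable, $g\in\C[u_1,u_2]$ and $d\geq0$, then
\[
\sum_{r_1+r_2=d}p(r_1)\,\big\langle(u_1-u_2)^{e+1}g;(r_1,r_2)\big\rangle_{(2)}=0.
\]
\end{lem}

\begin{proof}
The sum is obtained from $a(z_1)a(z_2)(y(z_1)-y(z_2))^{e+1}g(y(z_1),y(z_2))$ by applying $p(z_1\partial_{z_1})$, setting $z_1=z_2=z$ and taking the coefficient of $z^d$. The series is divisible by $(z_1-z_2)^{e+1}$, and the operator has order at most $e$.
\end{proof}

Let $F^hA^\lambda$ be the span of the $\langle g;r\rangle_\lambda$ with $\dep(r)\geq h$. This decreasing filtration is finite in each order. For a sorted filling $r$ define the ring
\[
R_r=\C[u_{b,j}]\big/\big((u_{b,j}-u_{b,j+1})^{\,r_{b,j+1}-r_{b,j}+1}\;:\;j<\lambda_b\big).
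\]

\begin{prop}\label{prop-red}
If $r$ is not sorted, then $\langle g;r\rangle_\lambda\in F^{\dep(r)+1}A^\lambda$. The assignments $g\mapsto\langle g;r\rangle_\lambda$ induce isomorphisms
\[
\bigoplus_{r\text{ sorted},\ \dep(r)=h}R_r\;\xrightarrow{\ \cong\ }\;F^hA^\lambda/F^{h+1}A^\lambda .
\]
\end{prop}

\begin{proof}
The filtration is a tensor product filtration, so we may take $\lambda=(i)$. Exchanging $r_j$ with $r_{j+1}$, and at the same time $u_j$ with $u_{j+1}$, does not change $\langle g;r\rangle_\lambda$. If $r_j>r_{j+1}$, this exchange raises the depth. This proves the first claim.

Let $r$ be sorted. Apply Lemma \ref{lem-two} in positions $j,j+1$ with $p(\rho)=\prod_{\nu=r_j+1}^{r_{j+1}}(\rho-\nu)$. It expresses $\langle(u_j-u_{j+1})^{r_{j+1}-r_j+1}g;r\rangle_\lambda$ through terms in which $(r_j,r_{j+1})$ is replaced by a pair with the same sum and with minimum less than $r_j$. Putting the minimum first, we see that these terms have larger depth. So the maps are well-defined, and they are onto by the first claim.

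Summing over $r_1$ and the differences $r_{j+1}-r_j$ gives
\[
\sum_{r\text{ sorted}}t^{|r|}\Hilb(R_r)=\frac1{(1-q)(1-t^i)}\prod_{e=1}^{i-1}\sum_{\delta\geq0}t^{e\delta}(1+q+\dots+q^\delta).
\]
The inner sum is $(1-t^e)^{-1}(1-qt^e)^{-1}$. The total is therefore the series in Lemma \ref{lem-one}(a), and the maps are bijective.
\end{proof}

\begin{defn}\label{defn-lead}
Let $f\in A_1^{\otimes n}$ be non-zero, trihomogeneous and $S_n$-invariant. Its \textit{shape} is the lexicographically largest $\lambda$ with $f_\lambda\neq0$. Its \textit{depth} is the largest $h$ with $f_\lambda\in F^hA^\lambda$. Its \textit{leading term} $\ini(f)$ is the class of $f_\lambda$ in
\[
F^hA^\lambda/F^{h+1}A^\lambda=\bigoplus_{\dep(d)=h}R^\lambda_d .
\]
Here $R^\lambda_d$ is the product of the rings $R_r$ over the finitely many sorted fillings of $\lambda$ with column sums $d$.
\end{defn}

\subsection{Green clasps}

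For $g\in\C[u_1,\dots,u_k]$ and $r\in\N^k$, define $\langle g;r\rangle\in A_\infty$ by linearity from $\langle u^\kappa;r\rangle=c_{\kappa_1}[r_1]\cdots c_{\kappa_k}[r_k]$. Let $V(u)=\prod_{b<b'}(u_b-u_{b'})$. Let $\cT$ be the polynomial ring on generators $\theta_e,\theta'_e$ of degree $e\geq1$. For $\tau\in\cT$ we write $\tau(u,r)$ for the result of the substitution
\[
\theta_e\mapsto\sum_bu_b^e,\qquad\theta_e'\mapsto\sum_br_bu_b^e .
\]

\begin{defn}\label{defn-green}
The \textit{green clasps of height} $k$ are the elements
\[
G_k(\tau,d)=\frac1{k!}\sum_{r\in\N^k,\ |r|=d}\big\langle V(u)^2\,\tau(u,r);r\big\rangle\in A_\infty\qquad(\tau\in\cT,\ d\geq0).
\]
\end{defn}

\begin{ex}\label{ex-hankel}
Expanding $V(u)^2$ shows that $G_k(1,0)$ is the Hankel determinant $\det(c_{i+j}[0])_{0\leq i,j<k}$. For $k=n+1$, the Jacobi--Trudi formula identifies it, up to sign, with the Schur function of the $(m+1)\times(n+1)$ box. This is the diagram in the not-a-hook relation of \cite{TVW}. Taylor coefficients of Hankel minors do not give all green clasps. For instance,
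\[
G_2(\theta'_1,1)=c_3[1]c_0[0]-2c_2[1]c_1[0]+c_1[1]c_2[0]
\]
is not a multiple of $(c_0c_3-c_1c_2)[1]$.
\end{ex}

Let $\lambda$ have columns of heights $k_1\geq\dots\geq k_L$, and let $d\in\N^L$. We place a green clasp on each column, that is, we define a linear map
\[
G_{\lambda,d}\colon\cT^{\otimes L}\to A_\infty,\qquad\tau_1\otimes\dots\otimes\tau_L\mapsto\prod_jG_{k_j}(\tau_j,d_j).
\]
Evaluating $\tau_j$ on the variables and entries of the $j^{\text{th}}$ column gives a ring homomorphism $\ev_d\colon\cT^{\otimes L}\to R^\lambda_d$. We denote its image by $H^\lambda_d$.

Let $D_\lambda$ be the product of the squared Vandermonde determinants of the columns. Its degree is $\sum_\square2l$. It is a non-zero-divisor in each $R_r$: this ring is free over $\C[u_{1,1},\dots,u_{k_1,1}]$, and $D_\lambda$ is a non-zero element of this subring plus a nilpotent element.

\begin{lem}(\textbf{From columns to rows})\label{lem-tri}
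Let $f=\Phi_n(G_{\lambda,d}(\tau))$. If $\ell(\lambda)>n$, then $f=0$. Otherwise $f_\mu=0$ unless $\lambda$ dominates $\mu$. Moreover, $f_\lambda$ lies in $F^{\dep(d)}A^\lambda$, and its class modulo $F^{\dep(d)+1}A^\lambda$ is $D_\lambda\ev_d(\tau)\in R^\lambda_d$.
\end{lem}

\begin{proof}
The element $\Phi_n(G_k(\tau,d))$ is a sum over maps $\phi\colon\{1,\dots,k\}\to\{1,\dots,n\}$, where strand $b$ is evaluated on $a_{\phi(b)}$ and $y_{\phi(b)}$. Suppose that $\phi$ is not injective, say $\phi(1)=\phi(2)$. Fix $r_3,\dots,r_k$, so that $r_1+r_2$ is fixed too. Then $\theta'_e$ evaluates to $r_1(u_1^e-u_2^e)$ plus a polynomial independent of $r_1$. Hence $V(u)^2\tau(u,r)$ is a sum of terms $r_1^e(u_1-u_2)^{e+1}g(u)$, and $\phi$ contributes zero by Lemma \ref{lem-two}. By symmetry, the $k!$ injective maps with a given image contribute equally.

So $f$ is a sum over choices of a $k_j$-element subset of $\{1,\dots,n\}$ for each column $j$. There is no such choice if $k_1>n$. A choice contributes to $f_\mu$ when each $b$ lies in exactly $\mu_b$ of the subsets. In this case, for all $i$,
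\[
\mu_1+\dots+\mu_i\leq\sum_j\min(i,k_j)=\lambda_1+\dots+\lambda_i .
\]
Equality for all $i$ forces the subsets to be $\{1,\dots,k_j\}$. Thus $f_\lambda=\sum_r\langle D_\lambda\tau(u,r);r\rangle_\lambda$, summed over all fillings with column sums $d$. Now apply Proposition \ref{prop-red}.
\end{proof}

Choose graded subspaces $U^\lambda_d\subset\cT^{\otimes L}$ that $\ev_d$ maps isomorphically onto $H^\lambda_d$.

\begin{cor}\label{cor-indep}
The map $\bigoplus_{\ell(\lambda)\leq n}\bigoplus_dU^\lambda_d\to A_n$ given by the $\Phi_n\circ G_{\lambda,d}$ is injective. A non-zero trihomogeneous element of its image, of shape $\lambda$, has its leading term in $\bigoplus_dD_\lambda H^\lambda_d$.
\end{cor}

\begin{proof}
Take a non-zero family $(\tau_{\lambda,d})$ whose terms contribute to a single tridegree. Let $\lambda$ be the lexicographically largest shape that occurs, and let $h$ be the smallest depth that occurs for $\lambda$. By Lemma \ref{lem-tri}, the image has no component of larger shape. Its $\lambda$-component lies in $F^hA^\lambda$, with class $(D_\lambda\ev_d(\tau_{\lambda,d}))_{\dep(d)=h}$. This class is non-zero.
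\end{proof}

\section{Proof of the presentation}\label{sec-proof}

We now bound the rings $H^\lambda_d$ from below and then apply Howe duality. Cohomology has complex coefficients, and a class in $H^{2e}$ is given degree $e$.

\subsection{Hyperquot schemes}

Fix a non-empty $\lambda$ with columns $k_1\geq\dots\geq k_L$, and an integer $N\geq k_1$. Put $k_0=N$. Let $Y_d$ be the projective scheme of chains of subsheaves
\[
\cO_{\PP^1}^N=K_0\supset K_1\supset\dots\supset K_L,\qquad\operatorname{rank}K_j=k_j,\quad\deg K_j=-d_j .
\]
The torus $T=(\C^*)^N$ acts on $Y_d$ through $\cO^N$. Let $\mathcal K_j$ be the universal bundles on $Y_d\times\PP^1$, and let $\eta$ be the class of a point of $\PP^1$. Define classes $\theta_{e,j},\theta'_{e,j}\in H_T^{2e}(Y_d)$ by
\begin{equation}\label{eq-ch}
\operatorname{ch}^T(\mathcal K_j)=k_j-d_j\eta+\sum_{e\geq1}\frac{\theta_{e,j}-\theta'_{e,j}\eta}{e!}.
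\end{equation}
They give graded ring homomorphisms $\cT^{\otimes L}\to H_T^*(Y_d)\to H^*(Y_d)$.

The next lemma is an instance of the diagonal method of Ellingsrud and Str{\o}mme \cite{ES}.

\begin{lem}\label{lem-gen}
The scheme $Y_d$ is smooth, and $\cT^{\otimes L}\to H^*(Y_d)$ is surjective.
\end{lem}

\begin{proof}
A subsheaf $K\subset\cO^N$ is a sum of line bundles of degree $\leq0$. Thus $\Ext^1(K,M)=0$ for every quotient $M$ of $\cO^N$. In particular, the Quot schemes of $\cO^N$ are smooth, and the spaces $\Hom(K,M)$ form vector bundles on products of Quot schemes.

Take two chains $K$ and $K'$, and put $M'_j=\cO^N/K'_j$. Consider
\[
\partial\colon\bigoplus_{j=1}^L\Hom(K_j,M'_j)\to\bigoplus_{j=1}^{L-1}\Hom(K_{j+1},M'_j),\qquad(\phi_j)\mapsto(\phi_j|_{K_{j+1}}-\overline{\phi}_{j+1}),
\]
where the bar denotes composition with $M'_{j+1}\to M'_j$. We claim that $\partial$ is onto. The sequences
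\[
\Hom(K_i,\cO^N)\to\Hom(K_i,M'_j)\to\Ext^1(K_i,K'_j)\to0
\]
are exact, so it suffices to treat the analogues of $\partial$ for the two outer terms. For the left term, solve for $\phi_2,\phi_3,\dots$ in turn. For the right term, solve for $\phi_{L-1},\phi_{L-2},\dots$ in turn. This is possible because $\Ext^1(K_j,K_j')\to\Ext^1(K_{j+1},K'_j)$ is onto on a curve. The claim follows.

In the product of the Quot schemes, $Y_d$ is the zero scheme of the canonical section of $\bigoplus_j\Hom(K_{j+1},\cO^N/K_j)$. The derivative of this section is $\pm\partial$, with $K'=K$. Hence $Y_d$ is smooth, with tangent space $\ker\partial$.

On $Y_d\times Y_d$ the kernels of $\partial$ form a vector bundle of rank $\dim Y_d$. The maps $K_j\to\cO^N\to M'_j$ give a section of it. Its zero scheme is the diagonal, because $K_j$ and $K_j'$ have the same rank and degree. So the class of the diagonal is the top Chern class of this bundle. By Grothendieck--Riemann--Roch it has the form $\sum_i\gamma_i\otimes\gamma_i'$ with $\gamma_i,\gamma'_i$ in the image of $\cT^{\otimes L}$. Every class $\gamma$ equals $\sum_i(\int\gamma\gamma_i)\gamma'_i$, and so lies in this image.
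\end{proof}

We will use two standard facts about a torus acting on a smooth projective variety $Y$, see \cite{BB,Br}. First, $H_T^*(Y)\to H_T^*(Y^T)$ is injective. Second, the Poincar\'e polynomial of $Y$ is $\sum_Cq^{n_C}\Hilb H^*(C)$. Here $C$ runs over the fixed components, and $n_C$ counts the tangent weights along $C$ that are positive on a fixed generic one-parameter subgroup.

A $T$-fixed chain is a direct sum $K_j=\bigoplus_{\beta=1}^NK_{\beta,j}$ with $K_{\beta,j}\subset\cO$. Let $\ell_\beta$ be the largest $j$ with $K_{\beta,j}\neq0$. The $\ell_\beta$ are a rearrangement of $\lambda_1,\dots,\lambda_N$, where we pad $\lambda$ with zeros. For $j\leq\ell_\beta$ we have $K_{\beta,j}\cong\cO(-r_{\beta,j})$, with $0=r_{\beta,0}\leq r_{\beta,1}\leq\cdots$. Each inclusion of line bundles is given by an effective divisor. Hence the fixed component with these discrete data is
\begin{equation}\label{eq-comp}
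C=\prod_\beta\prod_{j=1}^{\ell_\beta}\PP^{\,\delta_{\beta,j}},\qquad\delta_{\beta,j}=r_{\beta,j}-r_{\beta,j-1}.
\end{equation}

\begin{prop}\label{prop-quot}
The graded ring $H^*(Y_d)$ is a quotient of $H^\lambda_d$.
\end{prop}

\begin{proof}
On $C\times\PP^1$, the line bundle $\mathcal K_{\beta,j}$ has first Chern class $u_{\beta,j}-r_{\beta,j}\eta$ with $u_{\beta,j}\in H_T^2(C)$. By \eqref{eq-ch}, the classes $\theta_{e,j}$ and $\theta'_{e,j}$ restrict to $\sum_\beta u_{\beta,j}^e$ and $\sum_\beta r_{\beta,j}u_{\beta,j}^e$. The difference $u_{\beta,j}-u_{\beta,j+1}$ is the hyperplane class of $\PP^{\,\delta_{\beta,j+1}}$.

Arranged by decreasing $\ell_\beta$, the $r_{\beta,j}$ with $j\geq1$ form a sorted filling $r$ of $\lambda$ with column sums $d$. We have just seen that $\cT^{\otimes L}\to H_T^*(C)$ factors through $R_r$. So an element of $\ker(\ev_d)$ vanishes on all fixed components, hence in $H_T^*(Y_d)$, hence in $H^*(Y_d)$. Lemma \ref{lem-gen} finishes the proof.
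\end{proof}

\subsection{The Betti numbers}

Write $[i]!=\prod_{j=1}^i\frac{1-q^j}{1-q}$. For $0\leq j\leq L$, let $m_j$ be the number of $b\leq N$ with $\lambda_b=j$. The following formula is due to Chen \cite{Ch} for distinct ranks, see also Monavari and Ricolfi \cite{MoR}. We give a proof in our notation.

\begin{lem}\label{lem-betti}
We have
\[
\sum_dt^{|d|}\Hilb H^*(Y_d)=\frac{[N]!}{\prod_{j=0}^L[m_j]!}\prod_{(b,j)\in\lambda}\frac1{(1-q^{k_j-b}t^{\lambda_b-j+1})(1-q^{k_{j-1}-b+1}t^{\lambda_b-j+1})}.
\]
\end{lem}

\begin{proof}
\textbf{Tangent weights.} By the proof of Lemma \ref{lem-gen}, the tangent character at a fixed chain is $\sum_{j=1}^L\chi(K_j,K_{j-1}/K_j)$, where $\chi=\Hom-\Ext^1$. By Riemann--Roch, the part that maps summand $\beta$ to summand $\gamma$ has dimension
\[
r_{\gamma,\ell_\beta}\quad\text{if }\ell_\beta\leq\ell_\gamma,\qquad\qquad1+r_{\beta,\ell_\gamma+1}\quad\text{if }\ell_\beta>\ell_\gamma .
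\]
We choose the one-parameter subgroup so that $n_C$ is the sum of these numbers over $\beta<\gamma$.

Encode $(\ell_\beta)$ as a left-to-right ordering of the rows $1,\dots,N$ in which rows of equal length appear with decreasing index. Call such orderings \textit{admissible}. For a box $(b,j)$, let $\nu$ be the number of rows of length $j-1$ to the right of row $b$. The formulas above give $n_C=\sum_\square(\nu+(l+\nu)\delta)$, and we have $|d|=\sum_\square(a+1)\delta$. Summing over all $\delta$ in \eqref{eq-comp}, an admissible ordering $o$ contributes
\[
B(o)=\prod_{\square\in\lambda}\frac{q^\nu}{(1-q^{l+\nu}t^{a+1})(1-q^{l+\nu+1}t^{a+1})}.
\]

\textbf{Summation.} Put $\xi_b=q^{-b}t^{\lambda_b}$. For any ordering $o$ let
\[
W(o)=\prod_{b\text{ left of }b'}\frac{\xi_b-q\xi_{b'}}{\xi_b-\xi_{b'}}.
\]
Then $\sum_oW(o)=[N]!$ by \cite[III.(1.4)]{Ma}. Since $\xi_b=q\xi_{b+1}$ when $\lambda_b=\lambda_{b+1}$, only admissible orderings contribute.

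Let $\lambda_b>\lambda_{b'}$, and suppose that $b'$ is immediately to the left of $b$. Exchanging them multiplies $W$ by $(q-\xi)/(1-q\xi)$, where $\xi=\xi_b/\xi_{b'}$. In $B$, the exchange raises $\nu$ by one at the box $(b,\lambda_{b'}+1)$ and changes nothing else. Before the exchange this box has $l+\nu=b'-b-1$, so $q^{l+\nu}t^{a+1}=\xi/q$. Thus $B$ is multiplied by the same factor as $W$.

All admissible orderings arise by such exchanges from $o_0=(N,\dots,1)$, for which all $\nu$ vanish. Hence $\sum_oB(o)=[N]!\,B(o_0)/W(o_0)$. In $W(o_0)$, group the factors for $b<b'$ according to $b$ and $\lambda_{b'}$. They telescope to
\[
W(o_0)=\prod_{j=0}^L[m_j]!\;\prod_{(b,j)\in\lambda}\frac{1-q^{k_{j-1}-b+1}t^{\lambda_b-j+1}}{1-q^{k_j-b+1}t^{\lambda_b-j+1}}.
\]
The formula follows, since $l=k_j-b$ and $a=\lambda_b-j$.
\end{proof}

\begin{cor}\label{cor-bound}
Coefficientwise, $\sum_dt^{|d|}\Hilb(D_\lambda H^\lambda_d)\geq Z_\lambda(q,t)$.
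\end{cor}

\begin{proof}
This is clear for the empty diagram. Otherwise combine Proposition \ref{prop-quot} with Lemma \ref{lem-betti}, and let $N\to\infty$. The first denominator of each box is $1-q^lt^{a+1}$. The second tends to $1$ if $j=1$. If $j>1$, it is the factor $1-q^{l+1}t^a$ of the box $(b,j-1)$. The $q$-multinomial coefficient tends to the product of $(1-q^{l+1})^{-1}$ over the boxes with $a=0$. Multiplication by $D_\lambda$ is injective and supplies the numerator of $Z_\lambda$.
\end{proof}

\subsection{Howe duality and the presentation}

We use \eqref{eq-howe} through its character, the Cauchy identity \cite[I.(4.3)]{Ma}. By the hook formula \cite[I.3, Example 2]{Ma} we have
\begin{equation}\label{eq-hook}
Z_\lambda(q,q)=s_\lambda(1,q,q^2,\dots)^2,
\end{equation}
and so the Cauchy identity reads
\begin{equation}\label{eq-cauchy}
\sum_\lambda w^{|\lambda|}Z_\lambda(q,q)=\prod_{k,r\geq0}\frac1{1-wq^{k+r}}=\Hilb(A_\infty)\big|_{t=q}.
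\end{equation}

\begin{thm}(\textbf{The presentation})\label{thm-pres}
For every $n\geq0$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item The map $\bigoplus_{\ell(\lambda)\leq n}\bigoplus_dU^\lambda_d\to A_n$ is bijective.
\item $\Hilb(A_n)=\sum_{\ell(\lambda)\leq n}w^{|\lambda|}Z_\lambda(q,t)$.
\item The ideal $\ker\Phi_n$ is generated by the green clasps of height $n+1$.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{(a) and (b)}: Corollary \ref{cor-indep}, applied with $n$ large, shows that the $G_{\lambda,d}$ embed $\bigoplus_{\lambda,d}U^\lambda_d$ in $A_\infty$. With Corollary \ref{cor-bound} we get, coefficientwise,
\[
\Hilb(A_\infty)\;\geq\;\sum_{\lambda,d}w^{|\lambda|}t^{|d|}\Hilb(D_\lambda H^\lambda_d)\;\geq\;\sum_\lambda w^{|\lambda|}Z_\lambda(q,t).
\]
By \eqref{eq-cauchy} the outer terms agree at $t=q$. A series with non-negative coefficients that vanishes at $t=q$ is zero. Hence the embedding is bijective, and Corollary \ref{cor-bound} is an equality for each $\lambda$. The map $\Phi_n$ kills the summands with $\ell(\lambda)>n$ by Lemma \ref{lem-tri}. It is injective on the sum of the others by Corollary \ref{cor-indep}.

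\textbf{(c)}: We have just seen that $\ker\Phi_n$ is generated by the green clasps of all heights $k>n$. Split $u=(u',u'')$ and $r=(r',r'')$ after the first $n+1$ entries. The quotient $V(u)^2/V(u')^2$ is a polynomial that is symmetric in $u'$. So $V(u)^2\tau(u,r)$ is a sum of terms $V(u')^2\tau'(u',r')g(u'',r'')$ with $\tau'\in\cT$. For fixed $r''$, summing such a term over $r'$ gives a multiple of $G_{n+1}(\tau',d-|r''|)$.
\end{proof}

The first theorem of the introduction follows from Theorem \ref{thm-pres} and Lemma \ref{lem-reduce}, because $s_i$ and $c_k$ have degrees $i$ and $m-n+1+k$ as polynomials in $x$ and $y$.

\section{Applications}\label{sec-app}

We now turn to the two statements proposed in \cite{MM}.

\subsection{Plane partitions over a hook}

\begin{thm}(\textbf{The Molev--Mukhin conjecture})\label{thm-pp}
The Hilbert series of $\La(m|n)$ with respect to weight is $\sum_\pi q^{|\pi|}$, summed over the plane partitions $\pi$ with $\pi_{m+1,n+1}=0$.
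\end{thm}

\begin{proof}
Both sides are symmetric in $m$ and $n$, so let $e=m-n\geq0$. We use the diagonal slicing of \cite{OR}. Let $\pi^{j}$ be the partition formed by the entries $\pi_{i,i'}$ with $i-i'=j$. Plane partitions correspond to interlacing sequences $\cdots\prec\pi^{-1}\prec\pi^0\succ\pi^1\succ\cdots$ with almost all terms empty. The condition $\pi_{m+1,n+1}=0$ says that $\ell(\pi^e)\leq n$.

Fix $\pi^0=\mu$ and $\pi^e=\lambda$. The slices with $j\leq0$, with $1\leq j\leq e$ and with $j>e$ contribute, respectively,
\[
s_\mu(q,q^2,\dots),\qquad q^{e|\lambda|}s_{\mu/\lambda}(1,q,\dots,q^{e-1}),\qquad s_\lambda(1,q,\dots).
\]
Sum over $\mu$ with the identity $\sum_\mu s_\mu(X)s_{\mu/\lambda}(Y)=s_\lambda(X)\prod_{i,j}(1-X_iY_j)^{-1}$ from \cite[I.5, Example 26]{Ma}. The result is
\[
\prod_{i=1}^e\prod_{r\geq0}\frac1{1-q^{i+r}}\;\cdot\;q^{(e+1)|\lambda|}s_\lambda(1,q,\dots)^2 .
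\]
By \eqref{eq-hook}, the sum over $\ell(\lambda)\leq n$ is \eqref{eq-main} at $t=q$.
\end{proof}

\subsection{The cancellation property}

Let $n\geq1$ and put
\[
\Delta=\Phi_n(G_n(1,0))=\prod_ba_b[0]\prod_{b<b'}(y_b[0]-y_{b'}[0])^2\in A_n .
\]

\begin{prop}(\textbf{Removing a column})\label{prop-sat}
If $f\in A_1^{\otimes n}$ and $\Delta^\kappa f\in A_n$ for some $\kappa\geq0$, then $f\in A_n$.
\end{prop}

\begin{proof}
By induction we may take $\kappa=1$, and we may take $f$ non-zero and trihomogeneous. Then $f$ is $S_n$-invariant, since $\Delta$ and $\Delta f$ are. Let $\lambda$ be its shape.

\textbf{Claim.} We have $\ini(f)\in\bigoplus_dD_\lambda H^\lambda_d$.

Granting this, Lemma \ref{lem-tri} gives an element of $A_n$ with the same tridegree, shape and leading term as $f$. Subtracting it from $f$ gives zero, or lowers the shape, or keeps the shape and raises the depth. Only finitely many shapes and depths occur in one tridegree, so the proposition follows.

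To prove the claim, add a column of height $n$ on the left of $\lambda$. Call the result $\lambda^+$, and call the new variables $u_0=(u_{1,0},\dots,u_{n,0})$. Filling the new column with zeros gives a bijection $r\mapsto r^+$ from the sorted fillings of $\lambda$ with column sums $d$ to those of $\lambda^+$ with column sums $(0,d)$. There are ring homomorphisms
\[
R^\lambda_d\xrightarrow{\ \iota\ }R^{\lambda^+}_{(0,d)}\xrightarrow{\ \rho\ }R^\lambda_d,\qquad\rho\circ\iota=\mathrm{id}.
\]
Both fix the old variables, and $\rho$ sends $u_{b,0}$ to $u_{b,1}$ if $b\leq\ell(\lambda)$ and to $0$ otherwise. For the new column, $\theta'_e$ evaluates to zero, and $\rho$ sends the value of $\theta_e$ to $\sum_bu_{b,1}^e$. Hence $\rho(H^{\lambda^+}_{(0,d)})\subset H^\lambda_d$.

We have $\Delta\langle g;r\rangle_\lambda=\langle V(u_0)^2g;r^+\rangle_{\lambda^+}$. The depth of $r^+$ exceeds that of $r$ by the order of $f$, which is fixed. Moreover, $\iota$ is injective and $V(u_0)^2$ is a non-zero-divisor. Thus $\Delta f$ has shape $\lambda^+$, and $\ini(\Delta f)=V(u_0)^2\iota(\ini(f))$. By Theorem \ref{thm-pres}(a) and Corollary \ref{cor-indep}, this element lies in $\bigoplus_dV(u_0)^2D_\lambda H^{\lambda^+}_{(0,d)}$. Cancelling $V(u_0)^2$ and applying $\rho$ proves the claim.
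\end{proof}

Let $\partial$ be a derivation of $\C(v)$ and let $k\geq0$. Denote by $\partial_{(k)}$ the derivation of the fraction field of $\C\{v\}$ that satisfies $\partial_{(k)}\varphi(z)=z^k(\partial\varphi)(z)$ for $\varphi=v_i$. By the chain rule, this equation then holds for all $\varphi\in\C(v)$. So the construction is compatible with changes of variables, and
\begin{equation}\label{eq-der}
(\varphi\partial)_{(k)}=\sum_{j\geq0}\varphi[j]\,\partial_{(k+j)}.
\end{equation}

\begin{defn}
Let $\alpha\in\C[v]$ be irreducible, and let $\partial$ be a derivation of $\C[v]$. An element $f\in\C\{v\}$ \textit{cancels along} $(\alpha,\partial)$ if the elements $h_k=(\alpha^{-1}\partial)_{(k)}f$ of $\C\{v\}[\alpha[0]^{-1}]$ lie in $\C\{v\}$ for all $k\geq0$.
\end{defn}

By \eqref{eq-der} and triangularity, this holds if and only if the system
\begin{equation}\label{eq-system}
\partial_{(k)}f=\sum_{j\geq0}\alpha[j]\,h_{k+j}\qquad(k\geq0)
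\end{equation}
has a solution in $\C\{v\}$ with almost all $h_k$ zero.

\begin{lem}\label{lem-change}
Let $\C[v]\subset\C[v']$ be polynomial rings in the same number of variables, with pairs $(\alpha,\partial)$ and $(\alpha',\partial')$ as above. Assume that $\alpha'$ divides $\alpha$ but not the Jacobian. Assume also that $\partial'v_i\equiv\varphi\,\partial v_i$ modulo $\alpha'$ for all $i$, where $\varphi\in\C[v']$ is prime to $\alpha'$. Then $f\in\C\{v\}$ cancels along $(\alpha,\partial)$ if and only if it cancels along $(\alpha',\partial')$.
\end{lem}

\begin{proof}
Let $O$ be the localization of $\C[v']$ at $(\alpha')$. The inclusion is \'etale at this prime. Therefore $\alpha/\alpha'$ is a unit of $O$, we have $O\cap\C[v][\alpha^{-1}]=\C[v]$, and $\partial$ extends to $O$. The congruence gives
\[
\alpha'^{-1}\partial'=\psi\,\alpha^{-1}\partial+\partial''
\]
with $\psi$ a unit of $O$ and $\partial''$ a derivation of $O$.

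Identify $v_i'$ with $v_i'[0]$ and put $O_\infty=O[v'_i[r]:r\geq1]$. This ring contains all $\psi^{\pm1}[j]$ and is stable under all $\partial''_{(k)}$. By \eqref{eq-der}, all $(\alpha'^{-1}\partial')_{(k)}f$ lie in $O_\infty$ if and only if all $(\alpha^{-1}\partial)_{(k)}f$ do. By Remark \ref{rem-jac}, $O_\infty$ is also the polynomial ring over $O$ on the $v_i[r]$ with $r\geq1$. Comparing coefficients shows that the two conditions are the two cancellation properties.
\end{proof}

\begin{thm}(\textbf{The affine cancellation property})\label{thm-cancel}
Let $m,n\geq1$. An element $f\in\C\{x,y\}$ lies in $\La(m|n)$ if and only if it lies in $\C\{P,Q\}$ and cancels along $(x_1-y_1,\partial_{x_1}+\partial_{y_1})$.
\end{thm}

\begin{proof}
The two conditions define a subalgebra. It contains each $p_k[r]$, because $(\partial_{x_1}+\partial_{y_1})p_k$ is divisible by $x_1-y_1$. For the converse we may assume $m\geq n$.

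\textbf{Changing variables.} On $\C[P,y]$ take $\alpha=P(y_1)$, and define $\partial$ by
\[
\partial y_b=\delta_{b,1},\qquad\partial P(\zeta)=-\frac{P(\zeta)-P(y_1)}{\zeta-y_1}.
\]
Lemma \ref{lem-change} applies, with $\varphi=1$, to $\C[P,y]\subset\C[x,y]$ and the pair $(x_1-y_1,\partial_{x_1}+\partial_{y_1})$. Here the Jacobian is $\pm V(x)$.

It also applies, with $\varphi=1$, to $\C[P,y]\subset\C[s,a,y]$ and the pair $(a_1,\partial_{y_1})$. Here the Jacobian is $\pm V(y)$, and modulo $a_1$ the polynomial \eqref{eq-subst} is $\zeta-y_1$ times a polynomial free of $y_1$. So $f$ cancels along $(a_1,\partial_{y_1})$. As $f\in\C\{P,Q\}$ is $S_n$-invariant, it cancels along every $(a_b,\partial_{y_b})$. Now \eqref{eq-system} and Lemma \ref{lem-one}(b), applied in each tensor factor, give $f\in\C\{s\}\otimes A_1^{\otimes n}$.

\textbf{Clearing denominators.} Write $Q=\sum_jQ_j\zeta^j$. Then $\sum_jQ_jc_{k+j}=0$ for all $k\geq0$. By Cramer's rule and \eqref{eq-PQ}, the coefficients of $Q$ and $P$ are polynomials in the $s_i$, the $c_k$ and the inverse of $\det(c_{i+j})_{0\leq i,j<n}$. Their Taylor coefficients therefore lie in $\C\{s\}\otimes A_n[\Delta^{-1}]$. Thus $\Delta^\kappa f\in\C\{s\}\otimes A_n$ for some $\kappa$. Apply Proposition \ref{prop-sat} to the coefficient of each monomial in the $s_i[r]$, and conclude with Lemma \ref{lem-reduce}.
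\end{proof}

This is the affine version of Stembridge's theorem \cite{St}. A characterization by cancellation was proposed in \cite{MM}.

\subsection{The invariants of the arc space of $\gl_{m|n}$}

For a Lie superalgebra $\g$, let $\C\{\g\}$ be the free supercommutative algebra on the $\xi[r]$, where $\xi$ runs over a homogeneous basis of $\g^*$. The adjoint action on $\g[[z]]$ makes $\g[z]$ act on it by derivations. For $\g=\gl_{m|n}$ or $\osp_{2m+1|2n}$, the supertrace form identifies this module with the symmetric algebra of $\g[z,z^{-1}]/\g[z]$, which is the form used in \cite{MM}.

Let $\g$ be one of these two algebras, with diagonal Cartan subalgebra $\mathfrak h$. For a root $\alpha$, let $E_\alpha$ be a root vector and $\xi_\alpha$ the corresponding coordinate. Let $\partial_\alpha$ be the derivative on $\mathfrak h$ along $[E_\alpha,E_{-\alpha}]$. The next lemma follows Sergeev's argument for $\C[\g]^\g$ \cite{Se}, compare \cite{MM}.

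\begin{lem}\label{lem-chev}
Restriction $\C\{\g\}^{\g[z]}\to\C\{\mathfrak h\}$ is injective. Every element of its image cancels along $(\alpha,\partial_\alpha)$ for each root $\alpha$.
\end{lem}

\begin{proof}
Grade $\C\{\g\}$ by the number of root coordinates. The derivation given by $E_\alpha z^k$ has components of degrees $-1$, $0$ and $1$. Up to non-zero constants that do not depend on $k$, the first and the last are
\[
\sum_{j\geq0}\alpha[j]\frac{\partial}{\partial\xi_\alpha[k+j]}\qquad\text{and}\qquad\sum_{j\geq0}\xi_{-\alpha}[j]\,(\partial_\alpha)_{(k+j)}.
\]
Let $F\neq0$ be invariant, with lowest component $F_e$. The first operator kills $F_e$ for all $\alpha$ and $k$. Descending induction on $k$ gives $\partial F_e/\partial\xi_\alpha[k]=0$, so $e=0$. This proves injectivity.

Invariance under $\mathfrak h$ gives $F_1=0$. Take the coefficient of $\xi_{-\alpha}[0]$ in the degree one part of $(E_\alpha z^k)F=0$. This is \eqref{eq-system} for $F_0$, where $h_k$ is a fixed constant times the coefficient of $\xi_\alpha[k]\xi_{-\alpha}[0]$ in $F_2$.
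\end{proof}

\begin{thm}(\textbf{The invariants for $\gl_{m|n}$})\label{thm-inv}
Let $\g=\gl_{m|n}$. The algebra $\C\{\g\}^{\g[z]}$ is generated by the $(\str X^k)[r]$. Restriction to $\mathfrak h$ is an isomorphism onto $\La(m|n)$.
\end{thm}

\begin{proof}
The invariant $(\str X^k)[r]$ restricts to $p_k[r]$. By injectivity, it suffices to show that the restriction $f$ of any invariant lies in $\La(m|n)$. Restrict first to the even part $\gl_m\oplus\gl_n$. The Beilinson--Drinfeld--Ra\"is--Tauvel theorem then gives $f\in\C\{P,Q\}$. This settles the case $mn=0$. Otherwise, for $\alpha=x_1-y_1$ we may take $\partial_\alpha=\partial_{x_1}+\partial_{y_1}$. Lemma \ref{lem-chev} and Theorem \ref{thm-cancel} now show that $f\in\La(m|n)$.
\end{proof}

\begin{rem}
Molev and Ragoucy \cite{MR} constructed elements of $\mathfrak z(\widehat\gl_{m|n})$ whose symbols are the $(\str X^k)[0]$. These elements and their translates give the first inclusion in \eqref{eq-sandwich}. By Theorem \ref{thm-inv}, both inclusions are equalities. So every invariant of the arc space can be quantized, and \eqref{eq-main} describes the Poincar\'e--Birkhoff--Witt filtration of the center. As explained in \cite[Section 1.2]{MM}, it follows in particular that these elements and their translates generate the center.
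\end{rem}

\section{Generalization to $\osp_{2m+1|2n}$}\label{sec-osp}

Let $\g=\osp_{2m+1|2n}$. An element of $\mathfrak h$ has eigenvalues $0,\pm X_1,\dots,\pm X_m$ on the even part of the vector representation, and $\pm Y_1,\dots,\pm Y_n$ on the odd part. We embed $\C\{x,y\}$ in $\C\{\mathfrak h\}$ by $x_i=X_i^2$ and $y_j=Y_j^2$.

\begin{thm}(\textbf{The invariants for $\osp_{2m+1|2n}$})
The algebra $\C\{\g\}^{\g[z]}$ is generated by the $(\str X^{2k})[r]$. Restriction to $\mathfrak h$ is an isomorphism onto $\La(m|n)$.
\end{thm}

\begin{proof}
The invariant $(\str X^{2k})[r]$ restricts to $2p_k[r]$. Let $f$ be the restriction of an arbitrary invariant. The coefficients of $P$ and $Q$ generate the invariant polynomials of the even part $\mathfrak{so}_{2m+1}\oplus\mathfrak{sp}_{2n}$. Hence $f\in\C\{P,Q\}$ as before, which settles the case $mn=0$.

Otherwise, Lemma \ref{lem-chev} for the odd root $X_1-Y_1$ shows that $f$ cancels along $(X_1-Y_1,\partial_{X_1}+\partial_{Y_1})$. Lemma \ref{lem-change} applies to $\C[x,y]\subset\C[\mathfrak h]$ with $\varphi=2X_1$, so $f$ cancels along $(x_1-y_1,\partial_{x_1}+\partial_{y_1})$. Theorem \ref{thm-cancel} gives $f\in\La(m|n)$, and the injectivity in Lemma \ref{lem-chev} completes the proof.
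\end{proof}

\begin{rem}
The argument does not cover $\osp_{2m|2n}$. There the even part has the Pfaffian as an extra invariant, so restrictions need not lie in $\C\{P,Q\}$.
\end{rem}

\end{document}
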